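\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ee}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\gst}{g_{\mathrm{st}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ot}{O}
\DeclareMathOperator{\Ut}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
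\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Mixing time of Brownian motion]{Mixing time of Brownian motion on standard homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the total variation mixing time of any diffusion with Bakry--\'Emery curvature at least $\kappa>0$: up to an additive error $O(1/\kappa)$, it equals the $L^2$ mixing time.
We then compute it, up to a bounded error, for the quotient of a classical compact group by an arbitrary proper closed subgroup $H$, in terms of the $H$-invariants in the tensor powers of the standard representation.
For strongly isotropy irreducible spaces $G/H$ with $G$ simple the answer is $\log\rank G+O(1)$.
Furthermore, a sequence of standard homogeneous spaces has a cutoff if and only if its dimensions tend to infinity.
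\end{abstract}

\maketitle

\section{Introduction}

On many compact manifolds of large dimension, Brownian motion stays far from equilibrium until a definite time and then reaches it almost at once.
This is the \emph{cutoff phenomenon}, discovered for card shuffles by Aldous, Diaconis and Shahshahani.
Its study for diffusions goes back to Saloff-Coste \cite{SC94,SC04,SC10}.

Let $(M,g)$ be a complete connected Riemannian manifold of positive dimension, and let $\nu=e^{-U}\operatorname{vol}_g$ be a probability measure with $U$ smooth.
We write $P_t$ for the semigroup generated by $\operatorname{div}\nabla-\nabla U\cdot\nabla$, and $p_t(x,y)$ for its kernel with respect to $\nu$.
Brownian motion is the case where $M$ is compact and $U$ is constant.
For a starting point $x$ and $0<\epsilon<1$, the \emph{mixing time} and the \emph{$L^2$ mixing time} are
\begin{align*}
\tmix(\epsilon)&=\inf\big\{t>0:\ \tfrac12\|p_t(x,\cdot)-1\|_{1}\leq\epsilon\big\},\\
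\tau&=\inf\big\{t>0:\ \|p_t(x,\cdot)-1\|_{2}\leq1\big\}=\inf\{t>0:\ p_{2t}(x,x)\leq2\}.
\end{align*}
A sequence of diffusions has a \emph{cutoff} if $\tmix(\epsilon)/\tmix(\frac12)\to1$ for every $\epsilon$.

There are now general criteria for the existence of a cutoff.
Chen and Saloff-Coste \cite{CSC} gave one for the $L^p$ distances with $p>1$.
Salez \cite{Salez} treated total variation under non-negative curvature, and showed that the transition has width $O(1/\kappa)$ if $\Ric+\Hess U\geq\kappa g$ with $\kappa>0$; see also Pedrotti and Salez \cite{PS}.
As pointed out in \cite{CF,CFS}, criteria of this kind do not say when the transition takes place.
The time is known under a constraint on the spectral gap, by Chafa\"i and Fathi \cite{CF}.
Among homogeneous spaces it is known for the classical compact groups and symmetric spaces, by the case-by-case analysis of M\'eliot \cite{Meliot}, which is the work closest to ours.

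We consider the problem that these results leave open:
\begin{quote}
\it Locate the mixing time of a positively curved diffusion, and compute it for Brownian motion on compact homogeneous spaces that are not symmetric.
\end{quote}

Our first result answers the first part. Its upper bound is classical, and the content is the lower bound.

\begin{theorem}\label{thm:L1L2}
If $\Ric+\Hess U\geq\kappa g$ with $\kappa>0$, then, for every starting point and every $0<\epsilon<1$,
$$
\tau-\frac1\kappa\Big(2+\log\frac1{1-\epsilon}\Big)
\leq\tmix(\epsilon)\leq
\tau+\frac1\kappa\log\frac1\epsilon .
$$
\end{theorem}

Now let $G$ be a compact connected semisimple Lie group and let $H\neq G$ be a closed subgroup.
The negative of the Killing form induces the \emph{standard metric} $\gst$ on $G/H$, and we call $(G/H,\gst)$ a \emph{standard homogeneous space}.
Here $\tmix(\epsilon)$ and $\tau$ do not depend on the starting point.

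Suppose that $G$ is one of the simple groups $\Spin(n)$, $\Sp(n/2)$, $\SU(n)$, with standard representation $V=\C^n$.
Put $W=V$ in the first two cases and $W=V\oplus V^*$ in the third, and define
\begin{equation}\label{eq:theta}
m_k(H)=\dim\big(W^{\otimes k}\big)^H,
\qquad
\theta(H)=\max_{k\geq1}\Big(\frac{m_k(H)}{k!}\Big)^{1/k}.
\end{equation}

\begin{theorem}\label{thm:formula}
There is an absolute constant $C$ such that, for every such $G$, every closed subgroup $H\neq G$ and every $0<\epsilon<1$, Brownian motion on $(G/H,\gst)$ satisfies
$$
\Big|\tmix(\epsilon)-\log\big(n\,\theta(H)\big)\Big|\leq C+4\log\frac1{\epsilon(1-\epsilon)} .
$$
One can take $C=22$ when $n$ is larger than an absolute constant.
\end{theorem}

The subgroup $H$ may be disconnected or finite.
Since it may also contain any part of the center, the theorem covers all groups locally isomorphic to the three above.
Table~\ref{table} evaluates the formula in several families.
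The first two rows recover the cutoff times of \cite{Meliot}.
The second row also contains the ten infinite families of non-symmetric strongly isotropy irreducible spaces, together with their quotients.

\begin{table}[ht]
\caption{Mixing times of some standard homogeneous spaces.}\label{table}
\renewcommand{\arraystretch}{1.35}\small
\begin{tabular}{clcc}
No. & $G/H$ & order of $\theta(H)$ & $\tmix(\epsilon)$ up to $O_\epsilon(1)$\\ \hline\hline
1 & $G/H$ with $H$ central & $n$ & $2\log n$\\ \hline
2 & strongly isotropy irreducible & $1$ & $\log n$\\ \hline
3 & Stiefel manifolds of $k$-frames & $k$ & $\log n+\log k$\\ \hline
4 & $\SU(n)/\mathrm S(\Ut(n_1)\times\dots\times\Ut(n_s))$, $s\geq2$ & $\sqrt s$ & $\log n+\frac12\log s$\\ \hline
5 & $\SO(n)/A_n$ & $1$ & $\log n$\\ \hline
6 & $\SO(n)/\Z_n$, $n$ odd & $n/\log n$ & $2\log n-\log\log n$\\ \hline
\end{tabular}

\medskip
In every row $G$ is simple and classical.
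In rows 5 and 6, the alternating group and the cyclic group permute the coordinates of $\R^n$ transitively.
\end{table}

Our last result holds for all semisimple groups.

\begin{theorem}\label{thm:cutoff}
There are absolute constants $c,C>0$ such that every standard homogeneous space satisfies
$$
c\,\log\dim(G/H)\leq\tau\leq C\,\log\dim(G/H).
$$
Brownian motion on a sequence of standard homogeneous spaces has a cutoff if and only if $\dim(G/H)\to\infty$.
The cutoff takes place at time $\tau$ and has bounded width.
\end{theorem}

\begin{remark}
Up to scaling, Theorem~\ref{thm:cutoff} applies to every non-flat compact isotropy irreducible Riemannian manifold.
Indeed, such a manifold is homogeneous, and the central Killing fields span an isotropy-invariant subspace of each tangent space.
This subspace is zero unless the manifold is a flat torus.
So the isometry algebra is semisimple, and by irreducibility the metric is a multiple of the standard one.
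\end{remark}

The lower bounds in Theorems~\ref{thm:formula} and \ref{thm:cutoff} use a theorem of Guralnick and Tiep \cite{GT}, which depends on the classification of finite simple groups.
We do not determine the shape of the transition inside its bounded window.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the known facts that we use.
Theorem~\ref{thm:L1L2} is proved in Section~\ref{sec:curvature}.
Section~\ref{sec:classical} proves Theorem~\ref{thm:formula} and justifies Table~\ref{table}, and Section~\ref{sec:uniform} proves Theorem~\ref{thm:cutoff}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Positively curved diffusions}

Assume that $\Ric+\Hess U\geq\kappa g$ with $\kappa>0$, and let $\mu_t=p_t(x,\cdot)\,\nu$.
We need three standard inequalities.
The first is the spectral gap \cite[\S4.8]{BGL}:
\begin{equation}\label{eq:gap}
\|p_{t+u}(x,\cdot)-1\|_2\leq e^{-\kappa u}\,\|p_t(x,\cdot)-1\|_2\qquad(t>0,\ u\geq0).
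\end{equation}
The second is the dimension-free Harnack inequality of Wang \cite{Wang} (see also \cite[\S5.6]{BGL}).
For bounded measurable $f\geq0$, points $y,z\in M$ and $s>0$,
\begin{equation}\label{eq:harnack}
\big(P_sf(y)\big)^2\leq P_s(f^2)(z)\,\exp\Big(\frac{\kappa\,\dist(y,z)^2}{e^{2\kappa s}-1}\Big).
\end{equation}
The third follows from the local logarithmic Sobolev inequality by Herbst's argument \cite[\S\S5.4--5.5]{BGL}.
Every $1$-Lipschitz function $\phi$ has a finite mean $\bar\phi$ under $\mu_t$, and
\begin{equation}\label{eq:herbst}
\int e^{u(\phi-\bar\phi)}\,d\mu_t\leq e^{u^2/(2\kappa)}\qquad(u\in\R,\ t>0).
\end{equation}

\subsection{The heat trace of a standard homogeneous space}

Every standard homogeneous space satisfies $\Ric\geq\frac14\gst$, because its Ricci operator is $\frac14\mathrm{Id}$ plus half the Casimir operator of the isotropy representation \cite[\S1]{WZ}.
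Theorem~\ref{thm:L1L2} therefore gives
\begin{equation}\label{eq:standard}
|\tmix(\epsilon)-\tau|\leq8+4\log\frac1{\epsilon(1-\epsilon)}.
\end{equation}

We may assume that $G$ is simply connected.
For a dominant weight $\Lambda$, let $V_\Lambda$ be the irreducible representation with highest weight $\Lambda$, let $d_\Lambda$ be its dimension, and let $\lambda^\Lambda=\langle\Lambda,\Lambda+2\rho\rangle$ be its Casimir eigenvalue for the Killing form.
By the Peter--Weyl theorem (see \cite[\S5.6]{Wallach}),
\begin{equation}\label{eq:Z}
Z(t):=p_t(x,x)=\sum_\Lambda d_\Lambda\,\dim V_\Lambda^H\;e^{-t\lambda^\Lambda},
\end{equation}
and $\tau$ is the solution of $Z(2\tau)=2$.
In particular $Z_{G/H}\leq Z_G$ and $\tau(G/H)\leq\tau(G)$.
We write $\lambda_1(G/H)$ for the smallest positive exponent $\lambda^\Lambda$ that occurs in \eqref{eq:Z}.

Dominant weights have non-negative inner products, and $V_{\Lambda+\Lambda'}\subset V_\Lambda\otimes V_{\Lambda'}$.
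Hence (cf.\ \cite[\S2]{LRT})
\begin{equation}\label{eq:superadditive}
\lambda^{\Lambda+\Lambda'}\geq\lambda^\Lambda+\lambda^{\Lambda'},
\qquad
d_{\Lambda+\Lambda'}\leq d_\Lambda\,d_{\Lambda'}.
\end{equation}

\subsection{Tensor powers of the standard representation}

Let $G$, $V$ and $W$ be as in Theorem~\ref{thm:formula}.
We use Bourbaki's conventions for the weights $\ee_i$ and the fundamental weights $\omega_j$.

\begin{notation}\label{not:shapes}
Put $r=1$ for $\Spin(n)$ and $\Sp(n/2)$, and $r=2$ for $\SU(n)$.
With $V_1=V$ and $V_2=V^*$ we have $W=\bigoplus_{j\leq r}V_j$.
The character $\chi$ of $W$ is real and $|\chi|\leq2n$.

A \emph{shape} is an $r$-tuple $\alpha=(\alpha^j)_{j\leq r}$ of partitions.
Writing $f^\xi$ for the number of standard tableaux of a partition $\xi$ and $S_\xi$ for its Schur functor, we set
$$
|\alpha|=\sum_j|\alpha^j|,\qquad
w(\alpha)=\prod_j\frac{f^{\alpha^j}}{|\alpha^j|!},\qquad
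S_\alpha=\bigotimes_jS_{\alpha^j}(V_j).
$$

We fix a sufficiently large absolute constant $n_0\geq e^{12}$.
For $n\geq n_0$ we put $L=\lfloor n/\log n\rfloor$, so that $8\leq L\leq n/12$.
A shape is \emph{short} if each $\alpha^j$ has at most $L$ rows.
It is \emph{small} if each $\alpha^j$ has at most $L$ rows and at most $L$ columns.
We identify a short shape $\alpha$ with the dominant weight
$$
\sum_i\alpha^1_i\ee_i\quad(r=1),
\qquad
\sum_i\alpha^1_i\ee_i-\sum_i\alpha^2_i\ee_{n+1-i}\quad(r=2).
$$
This gives a meaning to $V_\alpha$, $d_\alpha$ and $\lambda^\alpha$, and we have $V_\alpha\subset S_\alpha$.

The short shapes are exactly the non-negative integral combinations of $\omega_1,\dots,\omega_L$ and, if $r=2$, of $\omega_{n-L},\dots,\omega_{n-1}$.
Let $\mathcal T$ be the set of non-negative integral combinations of the other fundamental weights.
Every dominant weight is uniquely of the form $\alpha+\Lambda$ with $\alpha$ short and $\Lambda\in\mathcal T$.
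\end{notation}

Since $W$ is self-dual we have $m_2(H)\geq1$, and clearly $m_k(H)\leq(2n)^k$.
So the maximum in \eqref{eq:theta} is attained, and
\begin{equation}\label{eq:thetarange}
2^{-1/2}\leq\theta(H)\leq2n.
\end{equation}
By Schur--Weyl duality \cite[\S6.1]{FH}, $V_j^{\otimes k}$ is the sum of $f^\xi$ copies of $S_\xi(V_j)$ over all partitions $\xi$ of $k$.
Therefore
\begin{equation}\label{eq:SW}
e^{b\chi}=\sum_\alpha b^{|\alpha|}\,w(\alpha)\,\chi_{S_\alpha},
\end{equation}
uniformly on $G$.
Integrating against the Haar probability measure of $H$, we get
\begin{equation}\label{eq:F}
F(b):=\int_He^{b\chi}=\sum_{k\geq0}\frac{m_k(H)}{k!}\,b^k=\sum_\alpha b^{|\alpha|}\,w(\alpha)\dim S_\alpha^H .
\end{equation}

\begin{remark}[Stable branching rules]\label{rem:branching}
For shapes $\alpha,\beta,\gamma$, let $c^\alpha_{\beta\gamma}$ be the product over $j$ of the Littlewood--Richardson coefficients $c^{\alpha^j}_{\beta^j\gamma^j}$.
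Let $\alpha$ be short.
By the rules of Littlewood ($r=1$) and Koike \cite{Koike} ($r=2$), all of which are in \cite{HTW}, the $G$-module $S_\alpha$ is a sum of modules $V_\beta$ with $\beta^j\subset\alpha^j$.
The multiplicity of $V_\beta$ is $\sum_\gamma c^\alpha_{\beta\gamma}$, where $\gamma$ runs over the partitions with even rows for $\Spin(n)$, the partitions with even columns for $\Sp(n/2)$, and the pairs with $\gamma^1=\gamma^2$ for $\SU(n)$.
We only use that this multiplicity is at most the sum over all shapes $\gamma$.
Computing the dimension of an induced representation of the symmetric group also gives
\begin{equation}\label{eq:LR}
\sum_\alpha c^\alpha_{\beta\gamma}\,w(\alpha)=w(\beta)\,w(\gamma).
\end{equation}
\end{remark}

Finally, we quote the solution of Larsen's conjecture.

\begin{theorem}[{\cite[Thm.~1.4]{GT}}]\label{thm:GT}
Let $V=\C^n$ with $n>6$, and let $\mathcal G$ be $\GL(V)$, $\Sp(V)$ or $\Ot(V)$.
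Let $\mathcal H$ be a Zariski closed subgroup of $\mathcal G$ with reductive identity component.
If $\mathcal H$ does not contain $[\mathcal G,\mathcal G]$, then
$\dim\End_{\mathcal H}(V^{\otimes4})>\dim\End_{\mathcal G}(V^{\otimes4})$.
\end{theorem}

\section{Mixing time under positive curvature}\label{sec:curvature}

Wang \cite{Wang} combined \eqref{eq:harnack} with the Gaussian integrability of the distance under $\nu$ to prove hypercontractivity.
We use the same combination under the law $\mu_t$ of the process.

\begin{proof}[Proof of Theorem~\ref{thm:L1L2}]
By \eqref{eq:gap}, $\|p_{\tau+u}(x,\cdot)-1\|_1\leq e^{-\kappa u}$ for $u\geq0$.
This is the upper bound.

For the lower bound, fix $t>\tmix(\epsilon)$ and put $\eta=1-\epsilon$ and $s=1/\kappa$.
We claim that
\begin{equation}\label{eq:claim}
\|p_{t+s}(x,\cdot)\|_2\leq e/\eta .
\end{equation}
Let $f\geq0$ be bounded with $\|f\|_2=1$, and let
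$$
A=\{z\in M:\ P_s(f^2)(z)\leq2/\eta\}.
$$
Markov's inequality gives $\nu(A)\geq1-\eta/2$.
The total variation distance between $\mu_t$ and $\nu$ is at most $\epsilon$, so $\mu_t(A)\geq\eta/2$.
Let $\phi=\dist(\cdot,A)$.
We apply \eqref{eq:harnack}, take the infimum over $z\in A$, and use $e^2-1>6$.
This gives
\begin{equation}\label{eq:pointwise}
P_sf\leq(2/\eta)^{1/2}\,e^{\kappa\phi^2/12}\qquad\text{on }M.
\end{equation}

The function $\phi$ is $1$-Lipschitz and vanishes on $A$.
Taking $u=-\kappa\bar\phi$ in \eqref{eq:herbst}, we get $\mu_t(A)\,e^{\kappa\bar\phi^2}\leq e^{\kappa\bar\phi^2/2}$, and hence
$$
e^{\kappa\bar\phi^2/6}\leq(2/\eta)^{1/3}.
$$
Next take $u=\sqrt{\kappa/3}\,\zeta$ in \eqref{eq:herbst} and average over a standard Gaussian variable $\zeta$.
We get
$$
\int e^{\kappa(\phi-\bar\phi)^2/6}\,d\mu_t\leq\mathbb E\,e^{\zeta^2/6}=\sqrt{3/2}.
$$
Since $\phi^2\leq2\bar\phi^2+2(\phi-\bar\phi)^2$, integrating \eqref{eq:pointwise} yields
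$$
\int f\,p_{t+s}(x,\cdot)\,d\nu=\int P_sf\,d\mu_t\leq(2/\eta)^{5/6}\sqrt{3/2}\leq e/\eta .
$$
The supremum over $f$ gives \eqref{eq:claim}.

We have $\|p_{t+s}(x,\cdot)-1\|_2\leq\|p_{t+s}(x,\cdot)\|_2$.
So \eqref{eq:claim} and \eqref{eq:gap} imply $\tau\leq t+s+\kappa^{-1}\log(e/\eta)$.
It remains to let $t$ decrease to $\tmix(\epsilon)$.
\end{proof}

\begin{remark}
By hypercontractivity \cite[\S\S5.2, 5.7]{BGL}, $P_u$ is a contraction from $L^2(\nu)$ to $L^p(\nu)$ when $e^{2\kappa u}\geq p-1$.
Hence, for each fixed $1\leq p<\infty$ and each fixed precision in $(0,1)$, the $L^p$ mixing time is also $\tau+O(1/\kappa)$.
\end{remark}

\section{Mixing time of quotients of classical groups}\label{sec:classical}

In this section $G$ is $\Spin(n)$, $\Sp(n/2)$ or $\SU(n)$, and we use Notation~\ref{not:shapes}.
We compare the heat trace $Z$ of $G/H$ with the generating function $F$ of \eqref{eq:F}.
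No branching rule from $G$ to $H$ is needed.

\subsection{The heat trace and the tensor invariants}

\begin{theorem}\label{thm:ZF}
Let $n\geq n_0$, let $H$ be a closed subgroup of $G$, and let $0<t\leq3\log n$.
\begin{enumerate}
\item If $t\geq\log n$, then $Z(2t)\leq\frac54F(a)$, where $a=ne^{6-t}$.
\item If $b=ne^{-8-t}$ is at most $\frac14$, then $F(b)\leq1+2Z(2t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write the dominant weights as $\alpha+\Lambda$, with $\alpha$ short and $\Lambda\in\mathcal T$.
We have $V_{\alpha+\Lambda}\subset S_\alpha\otimes V_\Lambda$.
By \eqref{eq:Z}, \eqref{eq:superadditive} and Lemma~\ref{lem:short}(1) below,
$$
Z(2t)\leq\sum_{\Lambda\in\mathcal T}d_\Lambda e^{-2t\lambda^\Lambda}
\sum_{\alpha\text{ short}}a^{|\alpha|}w(\alpha)\dim(S_\alpha\otimes V_\Lambda)^H .
$$
All terms are non-negative, so we may extend the inner sum to all shapes.
By \eqref{eq:SW} it then equals $\int_He^{a\chi}\chi_{V_\Lambda}$, which is at most $d_\Lambda F(a)$.
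Lemma~\ref{lem:tall} below finishes the proof of (1).

(2) We split the last sum in \eqref{eq:F}.
By Lemma~\ref{lem:RSK} below, the shapes that are not small contribute at most $1$.
By Remark~\ref{rem:branching} and \eqref{eq:LR}, the small shapes contribute at most
$$
\sum_{\beta\text{ small}}\dim V_\beta^H\sum_{\gamma,\alpha}c^\alpha_{\beta\gamma}\,b^{|\alpha|}w(\alpha)
=\Big(\sum_{\beta\text{ small}}b^{|\beta|}w(\beta)\dim V_\beta^H\Big)\Big(\sum_\gamma b^{|\gamma|}w(\gamma)\Big).
$$
The first factor is at most $Z(2t)$ by Lemma~\ref{lem:short}(2).
Since $\sum_{|\xi|=k}f^\xi\leq k!$, the second factor is at most $(1-b)^{-r}<2$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $n\geq n_0$ and $0<t\leq3\log n$.
\begin{enumerate}
\item If $\alpha$ is short and $t\geq1$, then $d_\alpha e^{-2t\lambda^\alpha}\leq w(\alpha)\,(ne^{6-t})^{|\alpha|}$.
\item If $\alpha$ is small, then $d_\alpha e^{-2t\lambda^\alpha}\geq w(\alpha)\,(ne^{-8-t})^{|\alpha|}$ and $\lambda^\alpha\leq|\alpha|$.
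\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=|\alpha|$ and $q=\sum_{i,j}(\alpha^j_i)^2$.
The formula $\lambda^\alpha=\langle\alpha,\alpha+2\rho\rangle$ reads
\begin{equation}\label{eq:casimir}
\begin{aligned}
2(n-2)\lambda^\alpha&=\textstyle\sum_i\alpha^1_i(\alpha^1_i+n-2i)&&\text{for }\Spin(n),\\
2(n+2)\lambda^\alpha&=\textstyle\sum_i\alpha^1_i(\alpha^1_i+n+2-2i)&&\text{for }\Sp(n/2),\\
2n\lambda^\alpha&=\textstyle\sum_{i,j}\alpha^j_i(\alpha^j_i+n+1-2i)-\frac1n(|\alpha^1|-|\alpha^2|)^2&&\text{for }\SU(n).
\end{aligned}
\end{equation}
For a short shape only indices $i\leq L$ occur, and the Cauchy--Schwarz inequality gives $k^2/n\leq2Lq/n\leq q/2$.
For a small shape we also have $\alpha^j_i\leq L$.
In all three cases it follows that
\begin{equation}\label{eq:casimirbounds}
\lambda^\alpha\geq\frac k2\Big(1-\frac{2L}n\Big)+\frac q{4n}\quad(\alpha\text{ short}),
\qquad
\lambda^\alpha\leq\frac k2\Big(1+\frac{2L}n\Big)\quad(\alpha\text{ small}).
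\end{equation}

The hook content formula says that
$\dim S_\xi(\C^m)=\frac{f^\xi}{|\xi|!}\prod(m+l-i)$,
where the product is over the boxes of $\xi$, the box in row $i$ and column $l$ having content $l-i$.
The contents of all the boxes of $\alpha$ add up to at most $q/2$.
Hence
$$
d_\alpha\leq\dim S_\alpha\leq w(\alpha)\,n^k\,e^{q/(2n)}.
$$
Since $t\geq1$ and $2tL/n\leq6$, this and \eqref{eq:casimirbounds} give (1).

Now let $m=\lfloor n/2\rfloor$.
The algebra $\fg_\C$ contains $r$ commuting copies of $\mathfrak{sl}(m,\C)$.
The first has the roots $\ee_i-\ee_l$ with $i,l\leq m$, and the second, if $r=2$, has those with $i,l>n-m$.
Under these subalgebras, a highest weight vector of $V_\alpha$ generates a module of dimension $\prod_j\dim S_{\alpha^j}(\C^m)$.
Thus
$$
d_\alpha\geq w(\alpha)(m-L)^k\geq w(\alpha)(n/3)^k .
$$
Since $3<e^2$, this and \eqref{eq:casimirbounds} give (2).
\end{proof}

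\begin{lemma}\label{lem:tall}
If $n\geq n_0$ and $t\geq\log n$, then $\sum_{\Lambda\in\mathcal T}d_\Lambda^2\,e^{-2t\lambda^\Lambda}\leq\frac54$.
\end{lemma}

\begin{proof}
Let $\omega$ be a fundamental weight in $\mathcal T$ and put $y_\omega=d_\omega^2e^{-2t\lambda^\omega}$.

Suppose first that $V_\omega$ is not a spin or half-spin representation.
Then $V_\omega$ or its dual has highest weight $\ee_1+\dots+\ee_p$ and lies in $\bigwedge^pV$, where $n/\log n<p\leq n/2$.
So $d_\omega\leq\binom np\leq(e\log n)^p$.
In the three cases of \eqref{eq:casimir}, $\lambda^\omega$ equals
$$
\frac{p(n-p)}{2(n-2)},\qquad\frac{p(n+2-p)}{2(n+2)},\qquad\frac{p(n-p)(n+1)}{2n^2},
$$
and each of these is at least $p/4$.
Hence $y_\omega\leq(e^2n^{-1/2}\log^2n)^p$.

For a spin or half-spin representation, $d_\omega\leq2^{n/2}$ and $\lambda^\omega=\frac{n(n-1)}{16(n-2)}\geq\frac n{16}$.
Hence $y_\omega\leq(2n^{-1/8})^n$.

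In both cases $y_\omega\leq2^{-L}$ if $n_0$ is large.
By \eqref{eq:superadditive}, the sum in the statement is at most $\prod_\omega(1-y_\omega)^{-1}\leq(1-2^{-L})^{-n}$, and this tends to $1$ as $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:RSK}
If $n\geq n_0$ and $0\leq b\leq\frac14$, then
$\sum_{\alpha\text{ not small}}b^{|\alpha|}w(\alpha)\dim S_\alpha\leq1$.
\end{lemma}

\begin{proof}
We use the usual first moment bound for monotone subsequences.
By the Robinson--Schensted--Knuth correspondence \cite[Ch.~7]{Stanley}, $f^\xi\dim S_\xi(\C^n)$ is the number of words of length $k=|\xi|$ in $n$ letters whose tableaux have shape $\xi$.
Put $\ell=L+1$.
If $\xi$ has at least $\ell$ columns, such a word has a weakly increasing subsequence of length $\ell$.
If $\xi$ has at least $\ell$ rows, it has a strictly decreasing one.
The number of words of length $k$ with one of these two properties is at most
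$$
2\binom k\ell\binom{n+\ell-1}\ell n^{k-\ell}\leq2\binom k\ell\frac{(2n)^\ell}{\ell!}\,n^{k-\ell}.
$$
Multiplying by $b^k/k!$ and summing over $k$ gives $2e^{bn}(2bn)^\ell/(\ell!)^2$.
The same sum over all words is $e^{bn}$.
Since $r\leq2$, the sum in the statement is at most
$$
4e^{2bn}\,\frac{(2bn)^\ell}{(\ell!)^2}\leq4e^{n/2}\Big(\frac{e^2n}{\ell^2}\Big)^{\ell}.
$$
As $\ell\sim n/\log n$, the right-hand side is $e^{-n/2+o(n)}$.
\end{proof}

\subsection{The mixing time}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By \eqref{eq:standard}, it suffices to bound $|\tau-\log(n\theta)|$, where $\theta=\theta(H)$.
For $n<n_0$ this follows from $0<\tau\leq\tau(G)$ and \eqref{eq:thetarange}.
For $n\geq n_0$ we show that
\begin{equation}\label{eq:tau}
\log(n\theta)-14\leq\tau\leq\log(n\theta)+7.
\end{equation}

Let $t=\log(n\theta)+7$.
By \eqref{eq:thetarange}, $\log n\leq t\leq2\log n+8\leq3\log n$.
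In Theorem~\ref{thm:ZF}(1) we have $a\theta=1/e$, so
$$
Z(2t)\leq\tfrac54\sum_{k\geq0}(a\theta)^k=\frac{5e}{4(e-1)}<2.
$$
This proves the upper bound in \eqref{eq:tau}.
It also shows that $\tau+4\leq2\log n+12\leq3\log n$.

For the lower bound, take $\beta$ as in Lemma~\ref{lem:lowdegree} below and put $k=|\beta|$.
Then $w(\beta)\geq1/k!\geq8^{-k}$, and Lemma~\ref{lem:short}(2) gives
$$
1=Z(2\tau)-1\geq d_\beta e^{-2\tau\lambda^\beta}\geq\big(\tfrac18ne^{-8-\tau}\big)^k .
$$
Thus $ne^{-8-\tau}\leq8$.
Now take $t=\tau+4$ in Theorem~\ref{thm:ZF}(2).
We have $b=ne^{-12-\tau}\leq8e^{-4}<\frac14$, so $F(b)\leq1+2Z(2t)\leq5$.
Each term $m_l(H)b^l/l!$ of $F(b)$ is therefore at most $5$, and so $b\theta\leq5$.
Hence $\log(n\theta)\leq\tau+12+\log5<\tau+14$.
\end{proof}

\begin{lemma}\label{lem:lowdegree}
If $n\geq n_0$ and $H\neq G$ is a closed subgroup, then $V_\beta^H\neq0$ for some small shape $\beta$ with $1\leq|\beta|\leq8$.
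In particular, $\lambda_1(G/H)\leq8$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be $\Ot(V)$, $\Sp(V)$ or $\GL(V)$ according to whether $G$ is $\Spin(n)$, $\Sp(n/2)$ or $\SU(n)$.
Let $\mathcal H$ be the Zariski closure in $\mathcal G$ of the image of $H$.
It is the complexification of a compact group, so it is reductive.
Its complex dimension is $\dim H<\dim G$, so it does not contain $[\mathcal G,\mathcal G]$.

Since $n>8$, the groups $G$ and $\mathcal G$ have the same invariants in $\End(V^{\otimes4})$.
By Theorem~\ref{thm:GT}, some non-trivial irreducible $G$-submodule of $\End(V^{\otimes4})\subset W^{\otimes8}$ has a non-zero $H$-fixed vector.
The module $W^{\otimes8}$ is a sum of modules $S_\alpha$ with $|\alpha|=8$, and these shapes are small.
The first assertion now follows from Remark~\ref{rem:branching}, and the second from Lemma~\ref{lem:short}(2).
\end{proof}

\subsection{Strongly isotropy irreducible spaces}

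To evaluate $\theta(H)$ we use the norms of $\chi$ in $L^k(H)$.
We have $m_k(H)=\int_H\chi^k\leq\|\chi\|_k^k$ and $k!\geq(k/e)^k$.
In the other direction, $\|\chi\|_k\leq\|\chi\|_{2k}=m_{2k}(H)^{1/2k}\leq2k\,\theta(H)$.
Hence
\begin{equation}\label{eq:psi1}
\frac12\,\sup_{k\geq1}\frac{\|\chi\|_k}k\leq\theta(H)\leq e\,\sup_{k\geq1}\frac{\|\chi\|_k}k .
\end{equation}

Let $u$ be the trace in the standard representation of $\Ot(m)$, $\Ut(m)$ or $\Sp(m)$.
By the first fundamental theorem of invariant theory, $\int|u|^{2k}$ is at most the number $(2k-1)!!\leq2^kk!$ of pairings of $2k$ points.
Passing to $\SO(m)$ multiplies this bound by at most $2$, and passing from $\Ut(m)$ to $\SU(m)$ does not change the law of $|u|$.
So, for all five families,
\begin{equation}\label{eq:subgaussian}
\|u\|_{2k}\leq2\sqrt k .
\end{equation}

Recall that $G/H$ is \emph{strongly isotropy irreducible} when the identity component $H_0$ acts irreducibly on $\fg/\fh$.

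\begin{theorem}\label{thm:SII}
If $G$ is a compact connected simple Lie group and $G/H$ is strongly isotropy irreducible, then Brownian motion on $(G/H,\gst)$ satisfies
$$
\tmix(\epsilon)=\log\rank G+O_\epsilon(1).
$$
\end{theorem}

\begin{proof}
Since $0<\tau\leq\tau(G)$, we may discard finitely many Lie algebras $\fg$.
So we may assume that $G$ is classical and simply connected.
Then $n$ is comparable to $\rank G$, and $2^{-1/2}\leq\theta(H)\leq\theta(H_0)$.
By Theorem~\ref{thm:formula}, it suffices to bound $\theta(H_0)$ from above.
With finitely many exceptions, $(\fg,\fh)$ is a classical symmetric pair \cite[Ch.~X]{Helgason} or belongs to one of ten non-symmetric families (see \cite{Wolf}, or \cite[Table~1]{LRT}).

In the symmetric case, $V|_{H_0}$ is a sum of at most two modules.
Each is the standard representation, or its dual, of a classical group onto which $H_0$ maps.
By \eqref{eq:subgaussian}, $\|\chi\|_k\leq8\sqrt k$, and so $\theta(H_0)\leq8e$.

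In the ten families, $H_0$ is covered by a product $K$ of at most two classical groups.
The module $V$ is an adjoint representation, a constituent of the symmetric or exterior square of a standard representation, or a tensor product of two standard representations.
Let $Y$ be the sum of the standard representations of the factors of $K$ and of their duals.
Then both $V$ and $V^*$ embed in $Y\otimes Y$, and \eqref{eq:subgaussian} gives
$$
m_k(H_0)\leq2^k\dim\big(Y^{\otimes2k}\big)^K=2^k\|\chi_Y\|_{2k}^{2k}\leq(128k)^k .
$$
Hence $\theta(H_0)\leq128e$.
\end{proof}

The first eigenvalues of the simply connected spaces in the ten families were computed by Lauret, Rossi Bertone and Tolcachier \cite[Table~2]{LRT}.
They tend to $\frac32$ or to $2$, while for spheres the limit is $\frac12$.
By Theorem~\ref{thm:SII}, these differences do not affect the cutoff time.

\subsection{Further examples}

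\begin{proposition}
The entries of Table~\ref{table} hold, with absolute implied constants in the column of $\theta(H)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:formula}, it suffices to estimate $\theta(H)$.
Row 2 was treated in the proof of Theorem~\ref{thm:SII}.

In row 1, $H$ acts trivially on $V\otimes V^*$.
So $m_2(H)\geq n^2$ and $n/\sqrt2\leq\theta(H)\leq2n$.

In row 3, the trace of $H$ on $V$ is $k'+u$, with $u$ as in \eqref{eq:subgaussian}.
Here $k'=k$ for real or complex frames, and $k'=2k$ for quaternionic frames.
Thus $k'\leq m_1(H)\leq\theta(H)\leq2e(k'+2)$.

In row 4, $m_2(H)\geq2s$, so $\theta(H)\geq\sqrt s$.
The law of $|\tr|$ on $H$ is the same as on $\prod_i\Ut(n_i)$.
The $2l$-th moment of $|\tr|$ on a unitary group is at most $l!$, so
$$
\int_H|\tr|^{2k}\leq\sum_{k_1+\dots+k_s=k}\binom{k}{k_1,\dots,k_s}^2\prod_ik_i!=s^kk!.
$$
Thus $\|\chi\|_k\leq2\sqrt{sk}$ and $\theta(H)\leq2e\sqrt s$.

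In row 5, $m_k(H)$ is the number of orbits of $A_n$ on $\{1,\dots,n\}^k$.
This is at most twice the number of partitions of a set with $k$ elements, hence at most $2\,k!$.
So $\theta(H)\leq2$.

In row 6, $\chi$ equals $n$ at the identity of $\Z_n$ and vanishes elsewhere.
So $\|\chi\|_k=n^{1-1/k}$, and the supremum in \eqref{eq:psi1} has order $n/\log n$.
\end{proof}

\begin{remark}
For odd $n\geq5$, the spaces $\SO(n)/\SO(n-1)$ and $\SO(n)/\Z_n$ have the same first eigenvalue $\frac{n-1}{2(n-2)}$, with the same multiplicity $n$.
Their cutoff times are asymptotic to $\log n$ and $2\log n$.
So the first eigenvalue and its multiplicity do not determine the cutoff time.
Neither does the local geometry, since $\SO(n)/A_n$ mixes in half the time needed by $\SO(n)$.
\end{remark}

\section{Uniform bounds for the mixing time}\label{sec:uniform}

In this section $G$ is any compact connected semisimple Lie group.

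\subsection{Small eigenvalues}

\begin{lemma}\label{lem:simple}
There is an absolute constant $\lambda_*\geq2$ such that $\lambda_1(G/H)\leq\lambda_*$ whenever $G$ is simple and $H\neq G$ is closed.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lowdegree}, only finitely many simply connected groups $G$ remain, so we may fix $G$.
We use the classical argument based on Jordan's theorem.

Suppose that $\lambda_1(G/H_i)\to\infty$ for a sequence of proper closed subgroups.
Then each non-trivial irreducible representation of $G$ has no non-zero $H_i$-fixed vector for large $i$.
So the Haar measures of the $H_i$ converge weakly to that of $G$.
It also follows that $\dim\End_{H_i}(\fg_\C)=1$ for large $i$.
The invariant subspace $\fh_i\neq\fg$ is then zero, and $H_i$ is finite.

By Jordan's theorem, $H_i$ has an abelian subgroup of index at most some $J=J(G)$.
The closed set of commuting pairs in $G\times G$ thus has measure at least $J^{-2}$ for $H_i\times H_i$.
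By weak convergence, it has positive Haar measure in $G\times G$.
This is impossible, because it is a proper analytic subset of a connected manifold.
\end{proof}

\begin{proposition}\label{prop:many}
Every standard homogeneous space $G/H$ has at least $\sqrt{\dim(G/H)}$ eigenvalues in $(0,\lambda_*]$, counted with multiplicity.
\end{proposition}

\begin{proof}
We may assume that $G=G_1\times\dots\times G_s$ with each $G_i$ simple, and that no $G_i$ is contained in $H$.
Let $E$ be the sum of the complex eigenspaces with eigenvalue in $(0,\lambda_*]$.
We claim that each $G_i$ acts non-trivially on $E$.

If the projection of $H$ to $G_i$ is not onto, this follows from Lemma~\ref{lem:simple}.
If it is onto, then $\fh$ contains an $H$-submodule that projects isomorphically onto $\fg_i$.
Since $\fg_i\not\subset\fh$, this submodule has a non-zero projection to some $\fg_j$ with $j\neq i$.
Hence $\Hom_H(\fg_i,\fg_j)\neq0$.
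So the irreducible $G$-module $(\fg_i)_\C\otimes(\fg_j)_\C$ has a non-zero $H$-fixed vector.
Its Casimir eigenvalue is $2$, and the claim follows.

Therefore $\fg$ embeds in $\mathfrak u(E)$, and $\dim(G/H)\leq\dim G\leq(\dim E)^2$.
\end{proof}

\subsection{Cutoff for standard homogeneous spaces}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Put $D=\dim(G/H)$.
Proposition~\ref{prop:many} gives $1=Z(2\tau)-1\geq\sqrt D\,e^{-2\tau\lambda_*}$, that is,
$$
\tau\geq\frac{\log D}{4\lambda_*}.
$$

For the upper bound, write $G=G_1\times\dots\times G_s$ as in the previous proof.
Then $G$ acts on $G/H$ by isometries with finite kernel, so $3s\leq\dim G\leq D(D+1)/2$.
In particular $D\geq2$.
Applying \eqref{eq:tau} and \eqref{eq:thetarange} to the trivial subgroup, and treating finitely many groups separately, we get $\tau(G_i)\leq C_1\log D$ for an absolute constant $C_1$.
Let $t=C_1\log D+2\log(2s)$.
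By \eqref{eq:gap} with $\kappa=\frac14$, we have $Z_{G_i}(2t)\leq1+\frac1{2s}$.
Hence
$$
Z_{G/H}(2t)\leq\prod_iZ_{G_i}(2t)\leq e^{1/2}<2,
$$
and so $\tau\leq t\leq C\log D$.

Now consider a sequence of standard homogeneous spaces.
If $D\to\infty$, then $\tau\to\infty$, and \eqref{eq:standard} gives a cutoff at time $\tau$ with bounded width.

Conversely, let $f$ be a real eigenfunction for $\lambda_1=\lambda_1(G/H)$, and start the process at a point $x$ where $|f|$ is maximal.
Since $e^{-t\lambda_1}f(x)=\int(p_t(x,\cdot)-1)f\,d\nu$, we have $\|p_t(x,\cdot)-1\|_1\geq e^{-t\lambda_1}$.
Proposition~\ref{prop:many} gives $\lambda_1\leq\lambda_*$, so
$$
\tmix(\epsilon)\geq\frac1{\lambda_*}\log\frac1{2\epsilon},
\qquad\text{while}\qquad
\tmix(\tfrac12)\leq\tau\leq C\log D .
$$
If $D$ is bounded along a subsequence, then for a small enough fixed $\epsilon$ we have $\tmix(\epsilon)\geq2\,\tmix(\frac12)$ along that subsequence.
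So there is no cutoff.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux.
\emph{Analysis and geometry of Markov diffusion operators}.
Springer, 2014.

\bibitem{CF} D.~Chafa\"i, M.~Fathi.
On cutoff via rigidity for high dimensional curved diffusions.
arXiv:2412.15969.

\bibitem{CFS} D.~Chafa\"i, M.~Fathi, N.~Simonov.
On the cutoff phenomenon for fast diffusion and porous medium equations.
arXiv:2503.11770.

\bibitem{CSC} G.-Y.~Chen, L.~Saloff-Coste.
The cutoff phenomenon for ergodic Markov processes.
\emph{Electron. J. Probab.} 13 (2008), 26--78.

\bibitem{FH} W.~Fulton, J.~Harris.
\emph{Representation theory. A first course}.
Springer, 1991.

\bibitem{GT} R.~M.~Guralnick, P.~H.~Tiep.
Decompositions of small tensor powers and Larsen's conjecture.
\emph{Represent. Theory} 9 (2005), 138--208.

\bibitem{Helgason} S.~Helgason.
\emph{Differential geometry, Lie groups, and symmetric spaces}.
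Academic Press, 1978.

\bibitem{HTW} R.~Howe, E.-C.~Tan, J.~F.~Willenbring.
Stable branching rules for classical symmetric pairs.
\emph{Trans. Amer. Math. Soc.} 357 (2005), 1601--1626.

\bibitem{Koike} K.~Koike.
On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters.
\emph{Adv. Math.} 74 (1989), 57--86.

\bibitem{LRT} E.~A.~Lauret, F.~Rossi Bertone, A.~Tolcachier.
First Laplace eigenvalue of strongly isotropy irreducible spaces.
arXiv preprint, November 2025.

\bibitem{Meliot} P.-L.~M\'eliot.
The cut-off phenomenon for Brownian motions on compact symmetric spaces.
\emph{Potential Anal.} 40 (2014), 427--509.

\bibitem{PS} F.~Pedrotti, J.~Salez.
The local product condition implies cutoff.
arXiv:2607.05345.

\bibitem{Salez} J.~Salez.
Cutoff for non-negatively curved diffusions.
arXiv:2501.01304.

\bibitem{SC94} L.~Saloff-Coste.
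Precise estimates on the rate at which certain diffusions tend to equilibrium.
\emph{Math. Z.} 217 (1994), 641--677.

\bibitem{SC04} L.~Saloff-Coste.
On the convergence to equilibrium of Brownian motion on compact simple Lie groups.
\emph{J. Geom. Anal.} 14 (2004), 715--733.

\bibitem{SC10} L.~Saloff-Coste.
Analysis on compact Lie groups of large dimension and on connected compact groups.
\emph{Colloq. Math.} 118 (2010), 183--199.

\bibitem{Stanley} R.~P.~Stanley.
\emph{Enumerative combinatorics, Vol.~2}.
Cambridge University Press, 1999.

\bibitem{Wallach} N.~Wallach.
\emph{Harmonic analysis on homogeneous spaces}.
Marcel Dekker, 1973.

\bibitem{Wang} F.-Y.~Wang.
Logarithmic Sobolev inequalities on noncompact Riemannian manifolds.
\emph{Probab. Theory Related Fields} 109 (1997), 417--424.

\bibitem{WZ} M.~Wang, W.~Ziller.
On normal homogeneous Einstein manifolds.
\emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 18 (1985), 563--633.

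\bibitem{Wolf} J.~A.~Wolf.
The geometry and structure of isotropy irreducible homogeneous spaces.
\emph{Acta Math.} 120 (1968), 59--148. Correction: \emph{Acta Math.} 152 (1984), 141--142.

\end{thebibliography}

\end{document}
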